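# Fitting tree metrics within a constant factor in every $\ell_p$ norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that fits a tree metric, or an ultrametric, to a distance matrix with $\ell_p$ error within an absolute constant of the optimum. The constant is the same for all $1\le p\le\infty$. The case $p=2$ is the least-squares problem of Cavalli-Sforza and Edwards (1967). For $1<p<\infty$ the best previous ratio was $O((\log n\log\log n)^{1/p})$. More generally, we obtain a constant ratio for every monotone doubling loss function. The algorithm is combinatorial and rests on a local-to-global theorem for ultrametrics.

## 1. Introduction

Let $V$ be a set of $n\ge2$ points. A *dissimilarity* $d$ assigns a number $d_{ij}\ge0$ to each unordered pair. It is an *ultrametric* if $d_{ij}\le\max(d_{ik},d_{kj})$ for all distinct $i,j,k$. It is a *tree metric* if $V$ can be mapped to the nodes of a tree with nonnegative edge lengths so that $d$ is the path distance. As in [13], extra nodes and zero distances are allowed.

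The *numerical taxonomy problem* asks, given $d$, for a tree metric or ultrametric $T$ minimizing $\|T-d\|_p$.

### Previous results

Cavalli-Sforza and Edwards [6] posed the problem for $p=2$. For $p=1,2$ it is NP-hard [10] and APX-hard [8]. The best known approximation ratios were as follows.

| Objective | Ultrametrics | Tree metrics |
|---|---|---|
| $\ell_0$ | $O(1)$ [9], improved to $5$ [7] | $O(1)$ [13] |
| $\ell_1$ | $O(1)$ [8], improved to $25.79$ [3] | $O(1)$ [8] |
| $\ell_p$, $1<p<\infty$ | $O((\log n\log\log n)^{1/p})$ [2] | $O((\log n\log\log n)^{1/p})$ [2] |
| $\ell_\infty$ | exact [11] | $3$ [1] |

The bound of Ailon and Charikar [2] dates from 2005, and they asked whether a constant ratio is possible. Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup [8] answered this for $p=1$ and explicitly left $p=2$ open.

A complementary line of work bounds the error by local violations of tree-likeness. Gromov [12] did this for $\ell_\infty$, and Yim and Gilbert [16] for $\ell_1$. These bounds compare the output with a hyperbolicity statistic, and they can exceed the optimum by an unbounded factor.

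### New results

**Theorem 1.** There are an absolute constant $C_0$ and a deterministic polynomial-time algorithm with the following property. Given a rational dissimilarity $d$ and $p\in[1,\infty]$, rational or infinite, it returns a tree metric $T$ with
$$\|T-d\|_p\le C_0\,\|T^*-d\|_p\qquad\text{for every tree metric }T^*.$$
The same holds with ultrametrics in place of tree metrics.

By APX-hardness, Theorem 1 is optimal up to the value of $C_0$ unless $\mathrm P=\mathrm{NP}$. Our $C_0$ is large, and we have not tried to optimize it.

Theorem 1 follows from a more general result. For $K\ge1$, a *$K$-doubling loss* is a nondecreasing function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$ and $\varphi(2s)\le K\varphi(s)$ for all $s$. For a vector $x$ indexed by pairs, write
$$\Phi(x)=\sum_e\varphi(|x_e|),\qquad N(x,s)=\#\{e:|x_e|>s\}.$$

**Theorem 2.** Given $K$ and evaluation access to a $K$-doubling loss, one can minimize $\Phi(T-d)$ in deterministic polynomial time within a factor $O(K^{18}\log 2K)$ over ultrametrics, and within a factor $O(K^{20}\log 2K)$ over tree metrics.

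Neither convexity nor continuity is assumed. The theorem covers $\ell_0$, the losses $s^p$ for $0<p<1$, and the Huber, Cauchy and truncated quadratic losses.

Both theorems come from a structural statement. Suppose each pair $e$ has an interval $[a_e,b_e]\subseteq[0,\infty)$. Call this system *$L$-consistent* if
$$a_{ij}\le\max_{e\in P}b_e\quad\text{for every path $P$ from $i$ to $j$ with at most $L$ edges.}$$
If this holds for paths of all lengths, some ultrametric lies in all the intervals [11]. We show that short paths suffice, at the price of errors controlled by the widths of the intervals.

Throughout, $q\ge4$ is an integer and
$$\Lambda=2^q,\qquad R=22\Lambda^2,\qquad S=2qR,\qquad L=5S.$$
None of these parameters depends on $n$.

**Theorem 3 (local to global).** Let $(a,b)$ be $L$-consistent and put $w=b-a$. One can compute in polynomial time an ultrametric $u$ such that, for every $d$ with $a\le d\le b$ and every $s>0$,
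$$N(u-d,16s)\le\frac8\Lambda\,N(u-d,s)+4\Lambda\,N(w,s).\tag{1}$$

Inequality (1) has the form of a good-$\lambda$ inequality [5]. After integrating against a doubling loss, the first term on the right can be absorbed into the left side. The fact that $L$ is polynomial in $\Lambda$ is what makes $C_0$ independent of $p$.

### Method and credit

The algorithm first widens the entries of $d$ into an $L$-consistent system of nearly minimum cost. Each constraint involves at most $L+1$ pairs, so the local-ratio method [4, 14] applies.

It then runs an agglomerative algorithm on the threshold graphs of $b$. A majority-type linkage rule on threshold graphs appears in [16]. Merging clusters under the guidance of auxiliary sets, while tracking cores with geometrically decaying tails, comes from [8, 3]. The new ingredients are the choice of guiding sets and the distributional analysis leading to (1). A related stability statement for partial ultrametrics appears in [15].

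The passage from ultrametrics to trees adapts [1, 8, 13].

Sections 2–5 prove Theorem 3. Sections 6 and 7 deduce Theorems 2 and 1. Section 8 gives a local characterization of the optimal error. All proofs are self-contained.

## 2. The linkage algorithm

Fix an $L$-consistent system $(a,b)$. We call thresholds *times*. Let $G_t$ be the graph on $V$ with edge set $\{e:b_e\le t\}$. Let $\rho_t$ be its unweighted shortest-path distance, possibly infinite, and let $B_t(v,r)$ be the closed ball. Distances do not increase with time.

Consistency says that, for $i\ne j$,
$$\rho_t(i,j)\le L\ \Longrightarrow\ a_{ij}\le t.\tag{2}$$

### Hubs

For an integer $k\ge0$, a vertex $v$ is *$k$-heavy* at time $t$ if $|B_t(v,1)|\ge\Lambda^k$. Take the balls $B_t(v,4)$ around all $k$-heavy vertices, and link two balls if they intersect. The union of the balls in a connected component is a *$k$-region*. The corresponding heavy vertices are its *centres*.

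Distinct $k$-regions at the same time are disjoint. Each $k$-region is contained in a $k$-region at every later time.

A $k$-region $X$ is a *hub of level $k$* at time $t$ if

- its $\rho_t$-diameter is at most $R$, and
- no $(k+1)$-heavy vertex is within $\rho_t$-distance $2S$ of $X$.

The hubs at a given time are pairwise disjoint. Indeed, every point of a hub of level greater than $k$ is within distance $4$ of a $(k+1)$-heavy vertex, so it cannot lie in a hub of level $k$.

### The algorithm

Say that $A$ *has a majority in* $X$ if $|A\cap X|>|A|/2$.

> Start with singleton clusters. Process the distinct values $t$ of $b$ in increasing order. For each hub $X$ at time $t$, merge all current clusters that have a majority in $X$. Let $u_{ij}$ be the time at which $i$ and $j$ first share a cluster.

Since hubs are disjoint, each step is well defined. At the last time, $G_t$ is complete and $V$ is a hub, so all points are merged. Thus $u$ is an ultrametric. Only levels $k\le\log_2 n$ occur, so the running time is polynomial.

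For real $t$, let $\mathcal P_t$ be the partition after all times at most $t$ have been processed. A union of disjoint sets, each with a majority in $X$, also has a majority in $X$. Consequently, for $t\ge\min_e b_e$:

$$\text{for each hub $X$ at time $t$, at most one cluster of $\mathcal P_t$ has a majority in $X$.}\tag{3}$$

### Cores

All clusters ever formed make up a rooted tree under inclusion. Give each cluster $A$ a *core* $A^\circ$ as follows. A singleton is its own core. If $A$ is created by merging at least two clusters at a hub $X$, put $A^\circ=A\cap X$.

Cores have three properties.

- We have $|A^\circ|>|A|/2$.
- From the creation of $A$ onward, $A^\circ$ has diameter at most $R$.
- The core of a cluster meets the core of its parent. Indeed, if the parent of $A$ is created at $X$, then $A^\circ$ and $A\cap X$ each contain more than half of $A$.

In particular, all distances within a cluster are finite from its creation onward. A cluster may still have large diameter, but it has few points far from its core.

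**Lemma 4 (tails).** Let $A$ be a cluster created by time $t$. Let $f:A\to\mathbb R$ be $1$-Lipschitz for $\rho_t$, with $f\le0$ on $A^\circ$. Then
$$\#\{x\in A:f(x)>S\}\le\frac1\Lambda\,\#\{x\in A:f(x)>0\}.$$

*Proof.* Put $\nu(r)=\#\{x\in A:f(x)>r\}$ and fix $r\ge0$. Consider the maximal descendants $C$ of $A$ whose cores contain a point with $f>r+R$. They are disjoint and different from $A$. They cover all points with $f>r+R$, because singletons are descendants.

By maximality, $f\le r+R$ on the core of the parent of $C$. That core meets $C^\circ$, which has diameter at most $R$. Hence $r<f\le r+2R$ throughout $C^\circ$.

Since $C^\circ$ is more than half of $C$, the cluster $C$ has fewer points with $f>r+2R$ than with $r<f\le r+2R$. Summing over $C$ gives
$$\nu(r+2R)\le\nu(r)-\nu(r+2R).$$
So $\nu(r+2R)\le\nu(r)/2$. Iterating $q$ times proves the lemma. ∎

## 3. Pairs merged too early

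**Lemma 5.** For every $s>0$,
$$\#\{e:a_e-u_e>s\}\le\frac2\Lambda\,\#\{e:b_e-u_e>s\}.$$

*Proof.* The pairs are partitioned into blocks $A\times A'$, where $A,A'$ are distinct children of one cluster. We prove the inequality in each block.

Suppose $A,A'$ are merged at a hub $X$ at time $t$, so that $u=t$ on the block. Put $\tau=t+s$ and $f(x)=\rho_\tau(x,X)-R$. Both cores meet $X$, so $f\le0$ on both. Let $A_+$ and $A'_+$ be the subsets of $A$ and $A'$ on which $f>0$.

If $a_{ij}>\tau$, then (2) gives
$$L<\rho_\tau(i,j)\le f(i)+f(j)+3R.$$
Since $L\ge2S+3R$, either $f(i)>S$ or $f(j)>S$. By Lemma 4, the number of such pairs in the block is at most
$$\frac1\Lambda\bigl(|A_+||A'|+|A||A'_+|\bigr).$$

On the other hand, the sets $A_+\times(A'\cap X)$ and $(A\cap X)\times A'_+$ are disjoint. Together they contain at least $\frac12(|A_+||A'|+|A||A'_+|)$ pairs. Each of these pairs has $\rho_\tau>R$, and therefore $b>\tau$. ∎

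## 4. Pairs merged too late

Fix $\sigma>0$ and define three graphs on $V$:
$$E=\{e:u_e-b_e>7\sigma\},\qquad F=\{e:u_e-a_e>\sigma\},\qquad W=\{e:w_e>\sigma\}.$$

**Proposition 6.** $\displaystyle |E|\le\frac8\Lambda|F|+(2\Lambda+16)|W|$.

Write $\deg_F(j,A)$ for the number of $F$-neighbours of $j$ in $A$, and put $\deg_F(j)=\deg_F(j,V)$. Use the same notation for $W$.

By (2), whenever $i\ne j$ and $\rho_t(i,j)\le L$, we have
$$u_{ij}>t+\sigma\ \Longrightarrow\ ij\in F,\tag{4}$$
$$ij\notin W\ \Longrightarrow\ \rho_{t+\sigma}(i,j)\le1.\tag{5}$$
The conclusion of (5) holds trivially for $i=j$.

### 4.1 Two types of pairs

Take a pair $yz\in E$, with its endpoints named so that $\deg_F(z)\ge\deg_F(y)$. Put
$$\tau=b_{yz},\qquad\mu=|B_\tau(z,1)|.$$

At time $\tau+6\sigma$, every $x\in B_{\tau+6\sigma}(z,L-1)$ is within distance $L$ of both $y$ and $z$. If $x\notin\{y,z\}$, then
$$\max(u_{xy},u_{xz})\ge u_{yz}>\tau+7\sigma,$$
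so $x$ is an $F$-neighbour of $y$ or $z$ by (4). Also $yz\in F$. Hence
$$|B_{\tau+6\sigma}(z,L-1)|\le2\deg_F(z).$$

Say the pair has *type I* if
$$\mu\le\frac2\Lambda\deg_F(z)+\Lambda\deg_W(z),\tag{6}$$
and *type II* otherwise. A pair of type II therefore satisfies
$$|B_{\tau+6\sigma}(z,L-1)|<\Lambda\mu,\qquad\deg_W(z)<\mu/\Lambda.\tag{7}$$

Pairs of type I will be easy to count. For type II, (7) says that the balls around $z$ have bounded growth and that few intervals at $z$ are wide. We show that a single hub then collects the nearby clusters.

### 4.2 A stable hub

Fix a pair $yz$ of type II. For $t\in[\tau,\tau+6\sigma]$, let $k(t)$ be the largest $k$ such that $B_t(z,L-2)$ contains a vertex that is $k$-heavy at time $t$. This function is nondecreasing, and
$$\mu/\Lambda<\Lambda^{k(t)}<\Lambda\mu.\tag{8}$$
The lower bound comes from $z$ itself, and the upper bound from (7).

So $k(t)$ takes at most two values. It is therefore constant, say equal to $k$, on $[t_0,t_0+3\sigma]$ for some $t_0\in\{\tau,\tau+3\sigma\}$. Put $t_m=t_0+m\sigma$ for $m=1,2,3$. Call a set $X$ *near* at time $t$ if $\rho_t(z,X)\le2S-2$.

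**Claim A.** Let $t\in[t_0,t_3]$. If $v\in B_t(z,L-2)$ is $k$-heavy at time $t$, then $\rho_{t+\sigma}(z,v)\le2$.

*Proof.* By (7) and (8), $|B_t(v,1)|>\deg_W(z)$. So some point of $B_t(v,1)$ is not a $W$-neighbour of $z$. By (5), that point is within distance $1$ of $z$ at time $t+\sigma$. ∎

**Claim B.** At each time $t\in[t_0,t_3]$, every near $k$-region $X$ is a hub of level $k$.

*Proof.* Choose a centre $v_0$ of $X$ within distance $2S+2$ of $z$. Any two centres are joined by a sequence of centres with consecutive distances at most $8$.

Suppose some centre is at distance at least $10\Lambda^2$ from $v_0$. Then there are centres $v_m$, for $1\le m\le\Lambda^2$, with
$$10m\le\rho_t(v_0,v_m)\le10m+7.$$
Their unit balls are disjoint and lie within distance $2S+10\Lambda^2+10\le L-1$ of $z$. By (8), these balls contain more than $\Lambda\mu$ points in total. This contradicts (7).

Thus $X$ has diameter at most $20\Lambda^2+8\le R$. Any vertex within distance $2S$ of $X$ is then within distance $4S+R-2\le L-2$ of $z$. Since $k(t)=k$, such a vertex is not $(k+1)$-heavy. ∎

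Choose $v^*\in B_{t_0}(z,L-2)$ that is $k$-heavy at time $t_0$. By Claim A, $\rho_t(z,v^*)\le2$ for all $t\ge t_1$. For $t\in[t_1,t_3]$, let $Y_t$ be the $k$-region containing $v^*$. Then
$$Y_t\supseteq B_t(v^*,4)\supseteq B_t(z,2),$$
and $Y_t$ is a hub by Claim B.

**Claim C.** At each time $t\in[t_1,t_3]$, every near hub has level $k$.

*Proof.* A near hub is within distance $2S$ of the $k$-heavy vertex $v^*$, so its level is at least $k$. It has a centre within distance $2S+2\le L-2$ of $z$, so its level is at most $k$. ∎

**Claim D.** Let $A\in\mathcal P_{t_1}$. Suppose $\rho_{t_1}(z,A^\circ)\le S+2$ and $A$ has a majority in $B_{t_2}(z,2)$. Then the cluster of $\mathcal P_{t_3}$ containing $A$ has a majority in $Y_{t_3}$.

*Proof.* The set $A$ has a majority in the hub $Y_{t_2}$. Let $t$ be the first time in $[t_1,t_2]$ at which $A$ has a majority in some hub, and call that hub $X$. A first time exists because the hubs change only at values of $b$.

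If $t=t_1$, then $A\in\mathcal P_t$. Otherwise $A$ remains a cluster until time $t$, when it can be merged only at $X$. In either case, the cluster of $\mathcal P_t$ containing $A$ has a majority in $X$.

The hub $X$ meets $A^\circ$, so $\rho_t(z,X)\le S+2+R\le2S-2$. By Claim C, it has level $k$.

For $t'\in[t,t_3]$, let $X_{t'}$ be the $k$-region at time $t'$ containing $X$. These sets increase with $t'$ and are near, so they are hubs by Claim B. By induction over the processing times, the cluster containing $A$ has a majority in $X_{t'}$ throughout. Indeed, the majority survives when the hub grows, and the cluster is then merged only with clusters having a majority in the same hub.

Finally, at time $t$ the region $X$ has a centre $v$ within distance $2S+2$ of $z$. Since $t+\sigma\le t_3$, Claim A gives $\rho_{t_3}(z,v)\le2$. Thus both $X_{t_3}$ and $Y_{t_3}$ contain $z$, and they are the same $k$-region. ∎

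**Lemma 7.** The endpoints of the type II pair $yz$ can be named $i,j$ so that the cluster $C\in\mathcal P_{t_3}$ containing $i$ satisfies
$$|C\cap B_\tau(j,1)|\le\frac1\Lambda\deg_F(j,C)+4\deg_W(j,C).\tag{9}$$

*Proof.* Since $u_{yz}>\tau+7\sigma>t_3$, the endpoints lie in different clusters of $\mathcal P_{t_3}$. By (3), one of these clusters has no majority in $Y_{t_3}$. Call it $C$, call its endpoint $i$, and call the other endpoint $j$.

Every $x\in C$ has $u_{jx}=u_{ji}>\tau+7\sigma$. By (4), every point of $C\cap B_{t_1}(j,L)$ is an $F$-neighbour of $j$.

The set $C$ is a disjoint union of clusters $A\in\mathcal P_{t_1}$. It suffices to prove (9) with each such $A$ in place of $C$.

*Case 1: $\rho_{t_1}(j,A^\circ)\ge S+2$.* Apply Lemma 4 to $f(x)=\max\{0,S+2-\rho_{t_1}(j,x)\}$. This gives
$$|A\cap B_{t_1}(j,1)|\le\frac1\Lambda|A\cap B_{t_1}(j,S+1)|\le\frac1\Lambda\deg_F(j,A).$$
Since $\tau\le t_1$, this suffices.

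*Case 2: $\rho_{t_1}(j,A^\circ)\le S+1$.* Apply Lemma 4 to $f(x)=\rho_{t_1}(x,A^\circ)$. At least three quarters of $A$ lies within distance $S$ of $A^\circ$ at time $t_1$. These points are within distance $2S+R+1\le L$ of $j$.

Suppose $\deg_W(j,A)<|A|/4$. By (5), $A$ then has a majority in $B_{t_2}(j,1)$. Since $\rho_\tau(j,z)\le1$, both hypotheses of Claim D hold. So $C$ has a majority in $Y_{t_3}$, a contradiction. Therefore $|A|\le4\deg_W(j,A)$, which suffices. ∎

### 4.3 Counting

*Proof of Proposition 6.* Fix $z$ and consider the type I pairs $yz$ in which $z$ is the endpoint chosen in Section 4.1. Take one with the largest $\tau=b_{yz}$. All the partners $y$ lie in $B_\tau(z,1)$, so their number is at most the right side of (6). Summing over $z$, the number of type I pairs is at most
$$\frac4\Lambda|F|+2\Lambda|W|.$$

Now group the type II pairs by the endpoint $j$ from Lemma 7 and by the offset $t_3-\tau\in\{3\sigma,6\sigma\}$. Fix a group, and let $I$ be the set of partners of $j$ in it.

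Choose $i\in I$ with the largest $\tau=b_{ij}$, and let $C$ be its cluster from Lemma 7. Then $I\cap C\subseteq C\cap B_\tau(j,1)$, so (9) bounds $|I\cap C|$. Remove the points of $C$ from $I$ and repeat until $I$ is empty.

The offset is fixed, so each later cluster belongs to the same partition or a finer one. It also contains a point outside all the clusters chosen before it. Hence the chosen clusters are disjoint. Summing (9) over them, the group has at most $\deg_F(j)/\Lambda+4\deg_W(j)$ pairs.

Summing over $j$ and the two offsets, the number of type II pairs is at most
$$\frac4\Lambda|F|+16|W|.$$
Adding the two bounds proves the proposition. ∎

## 5. Proof of Theorem 3

Let $a\le d\le b$ and $s>0$, and write $N_w=N(w,s)$. Apart from $N_w$ exceptional pairs, both $a_e$ and $b_e$ are within $s$ of $d_e$.

Proposition 6 with $\sigma=2s$ gives
$$\begin{aligned}\#\{u-d>16s\}&\le N_w+\#\{u-b>14s\}\\&\le N_w+\frac8\Lambda\bigl(\#\{u-d>s\}+N_w\bigr)+(2\Lambda+16)N_w.\end{aligned}$$
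Lemma 5 with $2s$ in place of $s$ gives
$$\begin{aligned}\#\{d-u>16s\}&\le N_w+\#\{a-u>2s\}\\&\le N_w+\frac2\Lambda\bigl(\#\{d-u>s\}+N_w\bigr).\end{aligned}$$
Add the two inequalities. Since $\Lambda\ge16$, the coefficient of $N_w$ is $2\Lambda+18+10/\Lambda\le4\Lambda$. This proves (1). ∎

For a $K$-doubling loss, from now on choose $q$ so that
$$16K^4\le\Lambda<32K^4.$$
Then $L=220q\Lambda^2=O(K^8\log2K)$.

**Corollary 8.** In the setting of Theorem 3, $\Phi(u-d)\le256K^8\,\Phi(w)$.

*Proof.* For $\lambda\ge0$, the set $J=\{x\ge0:\varphi(x)>\lambda\}$ is empty or is a half-line not containing $0$. By (1), taking a one-sided limit in $s$ if necessary,
$$\#\{e:|u_e-d_e|/16\in J\}\le\frac8\Lambda\#\{e:|u_e-d_e|\in J\}+4\Lambda\,\#\{e:w_e\in J\}.$$
Integrating over $\lambda$ and using the doubling condition gives
$$K^{-4}\Phi(u-d)\le\Phi\bigl((u-d)/16\bigr)\le\frac8\Lambda\Phi(u-d)+4\Lambda\,\Phi(w).$$
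Since $8/\Lambda\le K^{-4}/2$, we obtain $\Phi(u-d)\le8\Lambda K^4\Phi(w)\le256K^8\Phi(w)$. ∎

## 6. Choosing the intervals

**Lemma 9.** Given $d$, one can compute in polynomial time an $L$-consistent system with $a\le d\le b$ such that, for every ultrametric $u^*$,
$$\Phi(b-a)\le K^2(L+1)\,\Phi(u^*-d).$$

*Proof.* Let $H$ be the set of values of $d$. For the analysis, round each entry of $u^*$ to the nearest element of $H$, breaking ties downward. Rounding is monotone, so the result $\hat u$ is an ultrametric. Since $d_e\in H$, we have $|\hat u_e-d_e|\le2|u^*_e-d_e|$. Hence $\Phi(\hat u-d)\le K\Phi(u^*-d)$.

The algorithm maintains a budget $\pi_e$ for each pair, initially $0$. Let $a_e$ and $b_e$ be the least and greatest elements of
$$\{h\in H:\varphi(|h-d_e|)\le\pi_e\}.$$
This set contains $d_e$. It equals $H\cap[a_e,b_e]$, because $\varphi$ is monotone.

While the system is not $L$-consistent, find a pair $ij$ and a path that violates the condition. This can be done by breadth-first search in the graph $\{e:b_e<a_{ij}\}$, for each pair $ij$. Let $Z$ consist of $ij$ and the edges of the path, so $|Z|\le L+1$. Increase every budget in $Z$ by
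$$\delta=\min\bigl\{\varphi(|h-d_e|)-\pi_e:\ e\in Z,\ h\in H\setminus[a_e,b_e]\bigr\}.$$

Since $\hat u$ is an ultrametric, some $e\in Z$ has $\hat u_e\notin[a_e,b_e]$. So $\delta$ is well defined and positive. The same pair shows that the potential
$$\sum_e\min\bigl\{\pi_e,\varphi(|\hat u_e-d_e|)\bigr\}$$
increases by at least $\delta$. Meanwhile $\sum_e\pi_e$ increases by at most $(L+1)\delta$. Therefore, at all times,
$$\sum_e\pi_e\le(L+1)\Phi(\hat u-d).$$

Each step adds an element of $H$ to some interval, so there are at most $n^4$ steps. Finally, $b_e-a_e\le2\max(b_e-d_e,d_e-a_e)$, which gives $\varphi(b_e-a_e)\le K\pi_e$. Summing over $e$ proves the lemma. ∎

Lemma 9 and Corollary 8 prove **Theorem 2 for ultrametrics**, with ratio
$$\alpha=256K^{10}(L+1)=O(K^{18}\log2K).$$

## 7. Tree metrics and $\ell_p$ norms

### Proof of Theorem 2 for trees

For a root $r\in V$, put $h_i=d_{ri}$, with $h_r=0$, and define
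$$M=\max_ih_i,\qquad\beta_i=2(M-h_i),\qquad c_{ij}=2M-h_i-h_j,\qquad d'=d+c.$$
For a real vector $u$ satisfying the ultrametric inequality, define its *clipping* by
$$\bar u_{ij}=\min\{2M,\max(u_{ij},\beta_i,\beta_j)\}.$$
The vector $\max(\beta_i,\beta_j)$ is an ultrametric. Maxima and truncation preserve the ultrametric inequality, so $\bar u$ is an ultrametric.

Moreover, $\bar u-c$ is a tree metric. To see this, put $g=M-\bar u/2$. Then
$$0\le g_{ij}\le\min(h_i,h_j),\qquad g_{ij}\ge\min(g_{ik},g_{kj}).$$
Take a segment $[0,h_i]$ for each $i$, and glue segments $i$ and $j$ along $[0,g_{ij}]$. The second inequality makes the gluing transitive. The result is a rooted tree in which the ends of segments $i$ and $j$ are at distance $h_i+h_j-2g_{ij}=\bar u_{ij}-c_{ij}$.

The algorithm tries every root $r$. For each one, it computes an $\alpha$-approximate ultrametric $u$ for $d'$ and forms $T=\bar u-c$. It returns the best $T$.

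Let $T^*$ be any tree metric. Put $\varepsilon=|T^*-d|$, with $T^*_{ii}=\varepsilon_{ii}=0$. By averaging, some root $r$ satisfies
$$\sum_i\varphi(\varepsilon_{ri})\le\frac2n\Phi(\varepsilon).$$
For this root, the vector $2M-T^*_{ri}-T^*_{rj}+T^*_{ij}$ equals $2M$ minus twice the depth of the lowest common ancestor of $i$ and $j$. It is therefore at most $2M$ and satisfies the ultrametric inequality. Let $u^*$ be its clipping. Then
$$u^*_{ij}-c_{ij}=\max\bigl\{T^*_{ij}+(h_i-T^*_{ri})+(h_j-T^*_{rj}),\ |h_i-h_j|\bigr\}.$$
The first term is within $\varepsilon_{ri}+\varepsilon_{rj}$ of $T^*_{ij}$. The second is at most $T^*_{ij}+\varepsilon_{ri}+\varepsilon_{rj}$. Hence
$$|u^*_{ij}-d'_{ij}|\le\varepsilon_{ij}+\varepsilon_{ri}+\varepsilon_{rj}.$$
Since $\varphi(x_1+x_2+x_3)\le K^2\max_m\varphi(x_m)$, this gives
$$\Phi(u^*-d')\le K^2\Bigl(\Phi(\varepsilon)+(n-1)\sum_i\varphi(\varepsilon_{ri})\Bigr)\le3K^2\Phi(\varepsilon).$$

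Clipping projects $u_e$ onto an interval containing $u^*_e$. So $\bar u_e$ lies between $u_e$ and $u^*_e$, and
$$\Phi(T-d)=\Phi(\bar u-d')\le\Phi(u-d')+\Phi(u^*-d')\le3K^2(\alpha+1)\,\Phi(T^*-d).$$
The ratio is $O(K^{20}\log2K)$. ∎

### Proof of Theorem 1

Put $p_0=\lceil\log_2n\rceil$. For $p\ge p_0$, including $p=\infty$, every vector indexed by pairs satisfies
$$\|x\|_p\le\|x\|_{p_0}\le4\|x\|_p.$$
At the cost of a factor $4$, we may thus assume $p\le p_0$.

To keep the arithmetic exact, use the loss
$$\varphi(s)=2^{\lfloor p\lfloor\log_2s\rfloor\rfloor}\quad(s>0),\qquad\varphi(0)=0.$$
Its values on the inputs we need have polynomial bit length. It is $2^{p+1}$-doubling and satisfies $2^{-p-1}s^p\le\varphi(s)\le s^p$.

Theorem 2 therefore approximates $\|T-d\|_p^p$ within a factor $2^{O(p)}$, where the implied constant is absolute. Taking $p$-th roots proves the theorem. ∎

## 8. The optimal error is determined locally

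Yim and Gilbert [16] asked how norms of local violations control the error of the best fit. For ultrametrics, our results identify a local quantity that determines this error up to an absolute constant.

For $m\ge3$, call a vector $\gamma\ge0$ *$m$-feasible* if every set of at most $m$ points carries an ultrametric within $\gamma_e$ of $d_e$ on each of its pairs $e$. The ultrametrics on different sets need not agree. Let $\operatorname{loc}_{p,m}(d)$ be the infimum of $\|\gamma\|_p$ over $m$-feasible $\gamma$. Let $\operatorname{opt}_p(d)$ be the $\ell_p$ distance from $d$ to the set of ultrametrics.

**Corollary 10.** There is an absolute constant $C_1$ such that, for all $1\le p<\infty$, all $m\ge C_1^p$ and all $d$,
$$\operatorname{loc}_{p,m}(d)\le\operatorname{opt}_p(d)\le2^{17}\operatorname{loc}_{p,m}(d).$$
For any absolute constant in place of $2^{17}$, the size $m$ must be exponential in $p$.

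*Proof.* The first inequality follows by restricting a global ultrametric to each subset.

For the second, take $\varphi(s)=s^p$ and $K=2^p$. Then $L+1\le C_1^p$ for a suitable $C_1$. If $\gamma$ is $m$-feasible, the system $a=\max(0,d-\gamma)$, $b=d+\gamma$ is $L$-consistent. Corollary 8 gives
$$\|u-d\|_p\le(256\cdot2^{8p})^{1/p}\cdot2\|\gamma\|_p\le2^{17}\|\gamma\|_p.$$

For the last assertion, let $p'=\lfloor p\rfloor$, $n=2^{p'}+1$, $V=\{1,\dots,n\}$ and $d_{ij}=\log_2|i-j|$. Every ultrametric satisfies $u_{1n}\le\max_iu_{i,i+1}$. Since $d_{1n}=p'$ and $d_{i,i+1}=0$, we have $\operatorname{opt}_p(d)\ge p'/2$.

Within a set of at most $m$ points, every path from $i$ to $j$ has a step of length at least $|i-j|/m$. So the ultrametric $\min_P\max_{e\in P}d_e$, taken over paths $P$ in that set, lies between $d-\log_2m$ and $d$. Since $\binom n2\le4^p$, this gives $\operatorname{loc}_{p,m}(d)\le4\log_2m$.

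The ratio is thus at least $\lfloor p\rfloor/(8\log_2m)$. It stays bounded only if $m\ge2^{\Omega(p)}$. ∎
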